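\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\trel}{t_{\mathrm{rel}}}
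\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{A resolvent approach to monotonicity of Glauber dynamics in the couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the heat-bath dynamics of two ferromagnetic Ising models with ordered couplings on an arbitrary graph. Our first result is a dynamical Griffiths inequality: in zero field, the Laplace transform of the equilibrium autocorrelation function of any positive linear combination of spins is non-decreasing in every coupling. In particular, the integrated autocorrelation time of every spin is monotone.

We deduce Peres' conjecture on the monotonicity of the relaxation time up to a polynomial factor, for all graphs and all temperatures. Starting from a zero-field ferromagnet on $n$ vertices, lowering couplings and adding a non-negative external field increase the relaxation time and the mixing time by a factor of at most $O(n^6\log^3 n)$, uniformly in the couplings and the field. Hence every sequence of graphs has a single threshold temperature for polynomial mixing.
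\end{abstract}

\section{Introduction}

The heat-bath dynamics of a ferromagnetic Ising model is the basic example of a \textit{stochastically monotone} Markov process: its semigroup preserves the cone $\cF_+$ of increasing functions on $\{-1,1\}^V$. Such a process can be compared with any process whose generator lies above or below its own on $\cF_+$. This principle of \textit{propagation of order}, developed in general form by Kraaij and Schauer \cite{KS18}, describes how the dynamics depends on the external field.

It does not describe how the dynamics depends on the couplings $J$. A stronger coupling pushes a spin upwards in some configurations and downwards in others, so the generators are not ordered. One nevertheless expects a comparison of another kind, namely that a colder system is slower. Peres conjectured that, in zero field, the relaxation time satisfies
\begin{equation}\label{eqn:peres}
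J\le J' \quad\Longrightarrow\quad \trel(J)\le \trel(J'),
\end{equation}
see \cite{Nac03} and the open problems in \cite[Chapter 23]{LPW09}. To our knowledge it has remained open even whether polynomial mixing on a sequence of graphs implies polynomial mixing at all higher temperatures.

We approach this question through the resolvent of the generator $A_J$. Let $\pi_J$ be the Gibbs measure and let $M_w=\sum_x w_x\sigma_x$ with $w\geq0$. We prove that
\begin{equation}\label{eqn:intro_resolvent}
J\longmapsto \pi_J\big(M_w\,(z-A_J)^{-1}M_w\big)\quad\text{is non-decreasing for every } z\geq 0 .
\end{equation}
Multiplying by $z$ and letting $z\to\infty$ gives the classical monotonicity of $\pi_J(M_w^2)$. The case $z=0$ concerns integrated autocorrelations. We then show that the integrated autocorrelation of the magnetization determines the mixing time up to a polynomial in $n=|V|$. Together, these results give
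\begin{equation}\label{eqn:intro_poly}
J\le J',\ h\geq0 \quad\Longrightarrow\quad \trel(J,h)\le Cn^6\log^2(2n)\;\trel(J'),
\end{equation}
where $h$ is the external field and $C$ is an absolute constant. A similar bound holds for mixing times. There is no assumption on the graph, on its degrees or on the size of the couplings. We do not prove \eqref{eqn:peres} with constant one; Remark~\ref{remark:exact} explains where the method stops.

The proofs rest on two new inequalities.
\begin{enumerate}[(a)]
\item The first bounds the derivative of a Dirichlet form with respect to a coupling. It is obtained by reversing one of two clusters in a system of two replicas and keeping the larger of the two resulting values of the test function. The error term in this bound has a sign because the dynamics is stochastically monotone.
\item The second bounds covariances in a non-negative field by covariances of zero-field models on random subgraphs. By \eqref{eqn:intro_resolvent}, all these subgraphs are controlled by the full graph.
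\end{enumerate}
Inequality (b) shows that the dynamics keeps up with a slowly varying field. Propagation of order then traps the original process between two such dynamics.

\bigskip

We next describe earlier work and the ideas we take from it.

\cite{Nac03} proved \eqref{eqn:peres} for cycles with arbitrary couplings, where linear functions form an invariant subspace of the generator. \cite{Kar11} proved monotonicity in the temperature for the complete graph with equal couplings, where the magnetization is itself a Markov chain. Neither reduction is available on a general graph.

The comparison theorems of \cite{Pes73}, \cite{PW13} and \cite{FK13} concern chains with the same invariant measure. Direct comparison of Dirichlet forms, as in \cite{DS93}, permits different measures, but loses a factor exponential in $\sum_e(J'_e-J_e)$. \cite{BD24} bound the relaxation time by a monotone static quantity, an exponential of the integrated susceptibility, which is in general far from sharp.

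Monotonicity of static correlations is due to \cite{Gri67}, and its proof with two replicas to \cite{Gin70}. The two-replica clusters that we use in (a) come from \cite{CMR98}, see also \cite{MNS08}. For (b) we use the coupling of \cite{ES88}, its relation with even subgraphs \cite{GJ09}, and the unwinding of paths from \cite{JS93}. The last two were combined by \cite{GJ18} to study random-cluster dynamics, and our proof of (b) adapts that idea. Monotone dynamics started from the top configuration are compared with dynamics in a modified field in \cite{FY25}, which is similar in spirit to our final step.

\bigskip

Section~\ref{section:main} states the results. Section~\ref{section:graphs} applies them to sequences of graphs, boundary conditions and infinite systems. Section~\ref{section:proofs} contains the proofs, and Appendix~\ref{appendix} derives the cluster representations used there.

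\section{Main results}\label{section:main}

\subsection{Preliminaries}

Let $V$ be a set with $n\geq1$ elements and let $\cX=\{-1,1\}^V$ carry the coordinatewise order. Its largest and smallest elements are written $+$ and $-$. `Increasing' always means non-decreasing. A function $f$ is \textit{odd} if $f(-\sigma)=-f(\sigma)$ and \textit{even} if $f(-\sigma)=f(\sigma)$.

A vector of \textit{couplings} $J$ assigns a number $J_{xy}\in[0,\infty)$ to each unordered pair $xy$ of distinct vertices. A \textit{field} is a vector $h\in\bR^V$. Inequalities between vectors are understood coordinatewise. The Gibbs measure is
\[
\pi_{J,h}(\sigma)\propto\exp\Big(\sum_{xy}J_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Big).
\]
We omit $h$ from the notation when $h=0$, and we omit all subscripts when they are clear.

For $\Lambda\subseteq V$, let $P_\Lambda f$ be the conditional expectation of $f$ under $\pi$ given the spins outside $\Lambda$, and put $P_x=P_{\{x\}}$. We use the following standard form of the FKG inequality \cite{FKG71}, valid for all couplings and fields: $P_\Lambda$ preserves $\cF_+$, and
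\begin{equation}\label{eqn:fkg}
P_\Lambda(fk)\geq P_\Lambda f\cdot P_\Lambda k \qquad\text{if $f$ and $k$ are increasing in the spins of $\Lambda$.}
\end{equation}

\begin{definition}
The \textit{heat-bath dynamics} has generator, semigroup and Dirichlet form
\[
A_{J,h}=\sum_{x\in V}(P_x-\one),\qquad S_{J,h}(t)=\e^{tA_{J,h}},\qquad \cE_{J,h}(f)=\sum_{x\in V}\pi_{J,h}\big((f-P_xf)^2\big).
\]
The \textit{relaxation time} $\trel(J,h)$ is the inverse of the smallest positive eigenvalue of $-A_{J,h}$. The \textit{mixing time} $\tmix(J,h)$ is the first time at which the law of the process is within $1/4$ of $\pi_{J,h}$ in total variation, for every initial configuration.
\end{definition}

Applying the semigroup to an eigenfunction gives the usual bound
\begin{equation}\label{eqn:rel_mix}
\trel\le\tmix/\log2 .
\end{equation}

As in \cite{KS18}, write $\sigma[x,r]$ for $\sigma$ with the spin at $x$ set to $r$, and put $\Phi f(\sigma,x)=f(\sigma[x,1])-f(\sigma[x,-1])$. Then $\cF_+=\{f\mid\Phi f\geq0\}$, and
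\begin{equation}\label{eqn:Px}
\begin{aligned}
P_xf(\sigma)&=f(\sigma[x,-1])+p_x(\sigma)\,\Phi f(\sigma,x),\\
p_x(\sigma)&=\tfrac12+\tfrac12\tanh\Big(h_x+\sum_{y\ne x}J_{xy}\sigma_y\Big).
\end{aligned}
\end{equation}
Raising the field therefore changes the generator by a positive operator applied to $\Phi f$, which is the condition for propagation of order in \cite{KS18}. We need a version with a time-dependent field.

\begin{lemma}\label{lemma:propagation}
Fix $J$ and a continuous path of fields $h(s)$, $0\le s\le T$. Let $F\in\cF_+$ take values in $[0,1]$, and let $F_s$ solve
\begin{equation}\label{eqn:backward}
\partial_sF_s=-A_{J,h(s)}F_s,\qquad F_T=F .
\end{equation}
Then every $F_s$ lies in $\cF_+$ and takes values in $[0,1]$. If $h(s)\geq h$ for all $s$, then $F_0\geq S_{J,h}(T)F$. If $h(s)\le h$ for all $s$, then $F_0\le S_{J,h}(T)F$.
\end{lemma}

\begin{proof}
Indicate the field by a superscript. Then $F_s$ is the expectation of $P^{h(s_1)}_{x_1}\cdots P^{h(s_N)}_{x_N}F$, where $(s_i,x_i)$ are the points of a unit rate Poisson process on $[s,T]\times V$, listed in increasing time. Each factor preserves $\cF_+$ and the bounds $0$ and $1$. If $k\le k'$, $k'\in\cF_+$ and $h\le h'$, then $P_x^hk\le P_x^hk'\le P_x^{h'}k'$ by \eqref{eqn:Px}. Both comparisons follow by induction on the number of factors.
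\end{proof}

\subsection{Monotonicity of the resolvent}

For $w\in[0,\infty)^V$ put $M_w(\sigma)=\sum_xw_x\sigma_x$, and let $M(\sigma)=\sum_x\sigma_x$ be the magnetization. In zero field these functions are centred.

\begin{definition}
For $z\geq0$, set
\[
R_J(w,z)=\int_0^\infty\e^{-zt}\,\pi_J\big(M_w\,S_J(t)M_w\big)\,\dd t=\pi_J\big(M_w\,(z-A_J)^{-1}M_w\big),
\]
where for $z=0$ the inverse acts on centred functions. We write
\[
\cR(J)=\int_0^\infty\pi_J\big(M\,S_J(t)M\big)\,\dd t
\]
for the integrated autocorrelation of the magnetization.
\end{definition}

\begin{theorem}\label{theorem:resolvent}
If $J\le J'$, then $R_J(w,z)\le R_{J'}(w,z)$ for all $w\geq0$ and all $z\geq0$.
\end{theorem}

In particular, $\cR(J)$ and the integrated autocorrelation time $\int_0^\infty\pi_J(\sigma_xS_J(t)\sigma_x)\,\dd t$ of each spin are increasing in every coupling. Theorem~\ref{theorem:blocks} below allows arbitrary update rates and block updates.

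\begin{remark}
By the spectral theorem, $\pi_J(\sigma_xS_J(t)\sigma_x)=\bE\,\e^{-tY_J}$ for a positive random variable $Y_J$. For a single spin, Theorem~\ref{theorem:resolvent} says that $Y_J$ increases with $J$ in the integral stochastic order generated by the functions $y\mapsto(z+y)^{-1}$, $z\geq0$.
\end{remark}

\subsection{An upper bound for the mixing time}

The spectral theorem also gives
\begin{equation}\label{eqn:trivial}
\cR(J)\le\pi_J(M^2)\,\trel(J)\le n^2\,\trel(J).
\end{equation}
For a general monotone chain one cannot expect a converse, as a slow mode may be confined to a set of tiny probability. The next theorem provides a converse for the Ising model, and covers all non-negative fields at once.

\begin{theorem}\label{theorem:mixing}
Let $J$ be any couplings and put
\[
T=24\,n^2(n+1)^2\log^2(32n)\,\cR(J).
\]
Then for every field $h\geq0$,
\[
\trel(J,h)\le T/\log2,\qquad \tmix(J,h)\le\lceil\log_2(4n)\rceil\,T .
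\]
\end{theorem}

\subsection{The comparison of two dynamics}

Theorems~\ref{theorem:resolvent} and~\ref{theorem:mixing}, together with \eqref{eqn:trivial} and \eqref{eqn:rel_mix}, immediately give our main comparison, since $24/\log 2<35$.

\begin{theorem}\label{theorem:comparison}
Put $K_n=35\,n^4(n+1)^2\log^2(32n)$. If $J\le J'$ and $h\geq0$, then
\[
\trel(J,h)\le K_n\,\trel(J'),\qquad \tmix(J,h)\le\lceil\log_2(4n)\rceil\,K_n\,\tmix(J').
\]
\end{theorem}

By symmetry the same holds for $h\le0$. The restrictions on the fields cannot be dropped, even if $K_n$ is replaced by an arbitrary function of $n$.

\begin{example}
\textit{The colder system must have zero field.} Let $V=\{1,2,3\}$ and $h=(0,0,5K)$, and let $J_{12}=K$ be the only non-zero coupling. Then $\sigma_1+\sigma_2$ is an eigenfunction and $\trel(J,h)\geq(1-\tanh K)^{-1}$. Obtain $J'$ by adding the couplings $J'_{13}=J'_{23}=2K$. Updating the vertices $3,1,2$ in this order now leads from any configuration to $+$ with probability at least $1/8$. Hence $\trel(J',h)$ stays bounded as $K\to\infty$.

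\textit{The field must have one sign.} Take a path with four vertices, couplings $K$ and field $h=\frac K2(-1,1,1,-1)$. The configurations $+$ and $-$ have equal weight, and each neighbour of $-$ has relative weight $\e^{-3K}$. The indicator of $-$, used as a test function, gives $\trel(J,h)\geq\e^{3K}/8$. In zero field, $S_J(t)\sigma_x(+)$ is the survival probability of a random walk on the path which is killed at the endpoints at rate $1-\tanh K\geq\e^{-2K}$. So $\trel(J)=O(\e^{2K})$.
\end{example}

\begin{remark}\label{remark:exact}
Let $\varphi$ be a normalized eigenfunction of $-A_J$ with eigenvalue $1/\trel(J)$. Theorem~\ref{theorem:resolvent} gives
\[
\pi_J(\varphi M_w)^2\,\trel(J)\le\pi_{J'}(M_w^2)\,\trel(J').
\]
Thus the loss in \eqref{eqn:peres} is only a constant when $\pi_J(\varphi M)$ is of order $n$. The exact inequality \eqref{eqn:peres} would follow from Theorem~\ref{theorem:resolvent} for negative $z$, up to the first pole. Our proof uses $z\geq0$ to bound the term $-zf^2$ in \eqref{eqn:variational}, and it does not extend to that range.
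\end{remark}

\section{Ising models on graphs}\label{section:graphs}

\subsection{Temperature and subgraphs}

For a finite graph $G$ and $\beta\geq0$, write $\trel(G,\beta)$ and $\tmix(G,\beta)$ for the zero-field model with coupling $\beta$ on each edge.

\begin{corollary}
Let $G_k$ be finite graphs with $n_k\to\infty$ vertices.
\begin{enumerate}[(a)]
\item There is $\beta_*\in[0,\infty]$ such that $\tmix(G_k,\beta)$ is bounded by a polynomial in $n_k$ for every $\beta<\beta_*$, and for no $\beta>\beta_*$.
\item For $\beta<\beta_*$, a single polynomial in $n_k$ bounds the mixing times of all subgraphs of $G_k$, with any couplings in $[0,\beta]$ and any non-negative field.
\item If $a_k/\log n_k\to\infty$, then the lower and upper limits of $a_k^{-1}\log\tmix(G_k,\beta)$ are increasing in $\beta$.
\end{enumerate}
The same statements hold for the relaxation time, with the same $\beta_*$.
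\end{corollary}

\begin{proof}
Let $\beta_*$ be the supremum of the values of $\beta$ with polynomial mixing, and apply Theorem~\ref{theorem:comparison}. For (b), restore any missing vertices as isolated spins; this cannot decrease the mixing or relaxation time. The last sentence follows from Theorem~\ref{theorem:mixing}, \eqref{eqn:trivial} and \eqref{eqn:rel_mix}.
\end{proof}

\subsection{Boundary conditions}

Fixing some spins to $+1$ produces a non-negative field on the others. Theorem~\ref{theorem:comparison} with $J=J'$ therefore has the following consequence.

\begin{corollary}
In any region of $n$ vertices and for any ferromagnetic couplings, the mixing time with plus boundary conditions on any part of the boundary, and free boundary conditions on the rest, is at most $\lceil\log_2(4n)\rceil K_n$ times the mixing time with free boundary conditions.
\end{corollary}

\begin{example}
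By \cite{LS12}, the critical Ising model in a square of $\bZ^2$ with free boundary conditions has relaxation time polynomial in the side length. By Theorem~\ref{theorem:comparison}, one polynomial bounds the mixing time in the square for all nearest-neighbour couplings in $[0,\beta_c]$ and all non-negative fields.
\end{example}

\subsection{Infinite systems}

Theorem~\ref{theorem:resolvent} involves no constants and so passes to infinite volume. Let $V$ be countable and assume $\sup_x\sum_yJ_{xy}<\infty$. Define $R_J(w,z)\in[0,\infty]$ as before, with $\pi_J$ the free Gibbs state.

\begin{corollary}
If $J\le J'$ satisfy this assumption, then $R_J(w,z)\le R_{J'}(w,z)$ for all finitely supported $w\geq0$ and all $z\geq0$. In particular, the integrated autocorrelation time of a spin in the free state on $\bZ^d$ is increasing in $\beta$ and in $d$.
\end{corollary}

\begin{proof}
Take finite sets $V_k\uparrow V$ and set all couplings not contained in $V_k$ to zero. The Gibbs measures converge weakly to the free state. The flip rate at each vertex converges uniformly, so the semigroups converge strongly on continuous functions, see \cite[Section I.3]{Lig85}. Hence the autocorrelation functions converge pointwise. They are non-negative and uniformly bounded. Dominated convergence gives the claim for $z>0$, and monotone convergence gives it for $z=0$. To compare dimensions, set the couplings in one coordinate direction to zero.
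\end{proof}

\section{Proofs of main results}\label{section:proofs}

\subsection{The resolvent}

We prove Theorem~\ref{theorem:resolvent} for general block dynamics.

\begin{theorem}\label{theorem:blocks}
Fix rates $r_\Lambda\geq0$, $\Lambda\subseteq V$, and let $B_J=\sum_\Lambda r_\Lambda(P_\Lambda-\one)$, where the conditional expectations are taken under $\pi_J$. For $z>0$ and $w\geq0$, the quantity $\pi_J(M_w(z-B_J)^{-1}M_w)$ is increasing in each coupling.
\end{theorem}

Theorem~\ref{theorem:resolvent} is the case of unit rates on singletons, with $z=0$ obtained as a limit.

Fix $J$ and distinct vertices $u,v$, and put $g(\sigma)=\sigma_u\sigma_v$. Then
\[
\frac{\partial}{\partial J_{uv}}\pi_J(F)=\Cov(g,F)
\]
for each fixed function $F$. To represent this covariance, take three independent objects: configurations $\sigma$ and $\zeta$ with law $\pi_J$, and a set $\xi$ of pairs which contains each pair $e$ independently with probability $1-\e^{-4J_e}$. Define
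\begin{equation}\label{eqn:omega}
\omega=\{xy\in\xi\mid\sigma_x=\sigma_y\text{ and }\zeta_x=\zeta_y\},
\end{equation}
and let $C_x$ be the component of $x$ in the graph $(V,\omega)$. By Lemma~\ref{lemma:replica}, the law of $(\sigma,\zeta,\omega)$ is unchanged if we reverse both $\sigma$ and $\zeta$ on $C_x$, or if we replace $\sigma$ by $-\sigma$.

Consider the event
\[
D=\{\sigma_u=\sigma_v=1,\ \zeta_u\neq\zeta_v\}.
\]
On $D$ the clusters $C_u$ and $C_v$ are disjoint, and $\sigma=1$ on both. Let $\sigma^u$, $\sigma^v$ and $\sigma^{uv}$ be obtained by reversing $\sigma$ on $C_u$, on $C_v$ and on both, respectively. For $f\colon\cX\to\bR$, define the random variables
\[
\hat f=\max\{f(\sigma^u),f(\sigma^v)\}\quad\text{on }D,\qquad \Delta f=\one_D\,\big(f(\sigma)-\hat f\,\big).
\]
Inside expectations, a function without an argument is evaluated at $\sigma$.

\begin{lemma}\label{lemma:rearrangement}
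If $f$ and $k$ are odd and $w\geq0$, then
\begin{align}
\Cov\big(g,(f-k)^2\big)&\le8\,\bE\big[(f-k)(\Delta f-\Delta k)\big],\label{eqn:square}\\
\Cov(g,M_wf)&\geq4\,\bE\big[M_w\,\Delta f\big].\label{eqn:source}
\end{align}
\end{lemma}

\begin{proof}
For any $F$, independence gives
\[
\Cov(g,F)=\bE\big[(g(\sigma)-g(\zeta))F(\sigma)\big]=2\,\bE\big[\one_{\{g(\sigma)\neq g(\zeta)\}}\,g(\sigma)F(\sigma)\big].
\]
The event $\{g(\sigma)\neq g(\zeta)\}$ implies $C_u\neq C_v$, and it is invariant under reversing both replicas on $C_u$ or on $C_v$. It is the disjoint union of $D$ and the three images of $D$ under these reversals. Therefore
\[
\Cov(g,F)=2\,\bE\Big[\one_D\big(F(\sigma)-F(\sigma^u)-F(\sigma^v)+F(\sigma^{uv})\big)\Big].
\]
Let $\iota$ be the map that reverses both replicas on $C_u$ and on $C_v$, and then changes the sign of the whole first replica. It preserves the law and the event $D$, and on $D$ it acts by
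\[
(\sigma,\sigma^u,\sigma^v)\longmapsto(-\sigma^{uv},-\sigma^v,-\sigma^u).
\]
For even $F$ it follows that
\begin{equation}\label{eqn:cov_even}
\Cov(g,F)=4\,\bE[\one_DF(\sigma)]-2\,\bE\big[\one_D\big(F(\sigma^u)+F(\sigma^v)\big)\big].
\end{equation}
Moreover, for odd $f$ the map $\iota$ sends $\hat f$ to $-\check f$, where $\check f=\min\{f(\sigma^u),f(\sigma^v)\}$.

Take $F=(f-k)^2$. Matching two pairs of numbers in increasing order minimizes the sum of squared differences, so
\[
F(\sigma^u)+F(\sigma^v)\geq(\hat f-\hat k)^2+(\check f-\check k)^2 .
\]
By the symmetry $\iota$, the two terms on the right have the same expectation on $D$. Thus \eqref{eqn:cov_even} gives
\[
\Cov(g,F)\le4\,\bE\big[\one_D\big((f-k)^2-(\hat f-\hat k)^2\big)\big].
\]
Now \eqref{eqn:square} follows from $a^2-b^2\le2a(a-b)$.

Next take $F=M_wf$. We claim that on $D$,
\begin{equation}\label{eqn:source_pointwise}
F(\sigma^u)+F(\sigma^v)\le M_w(\sigma)\hat f+M_w(\sigma^{uv})\check f .
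\end{equation}
Suppose that $f(\sigma^u)\geq f(\sigma^v)$; the other case is symmetric. Linearity gives $M_w(\sigma)+M_w(\sigma^{uv})=M_w(\sigma^u)+M_w(\sigma^v)$. Hence the right side of \eqref{eqn:source_pointwise} exceeds the left side by
\[
\big(M_w(\sigma)-M_w(\sigma^u)\big)\big(f(\sigma^u)-f(\sigma^v)\big),
\]
which is non-negative because $\sigma\geq\sigma^u$. The two terms on the right of \eqref{eqn:source_pointwise} are again exchanged by $\iota$. So \eqref{eqn:cov_even} gives $\Cov(g,F)\geq4\,\bE[\one_DM_w(f-\hat f)]$, which is \eqref{eqn:source}.
\end{proof}

The second lemma connects $\Delta$ with the order on $\cX$.

\begin{lemma}\label{lemma:delta_monotone}
Suppose that $k\in\cF_+$ does not depend on the spins in $\Lambda$. Then, for fixed $\zeta$ and $\xi$, the function $\sigma\mapsto\Delta k$ is increasing in the spins of $\Lambda$.
\end{lemma}

\begin{proof}
On $D$ we have $\sigma^u,\sigma^v\le\sigma$, so $\Delta k\geq0$ everywhere. Let $\sigma\le\tau$ agree outside $\Lambda$. If $D$ fails for $\sigma$, then $\Delta k$ vanishes at $\sigma$ and there is nothing to prove. Otherwise $D$ holds for both $\sigma$ and $\tau$.

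On $D$, the cluster $C_u$ consists of the vertices joined to $u$ by a path in $\xi$ along which $\zeta$ is constant and the first replica equals $1$. Hence $C_u(\sigma)\subseteq C_u(\tau)$, and so $\tau^u\le\sigma^u$ outside $\Lambda$. It follows that $k(\tau^u)\le k(\sigma^u)$. Likewise $k(\tau^v)\le k(\sigma^v)$, while $k(\tau)=k(\sigma)$. Thus $\Delta k$ is at least as large at $\tau$ as at $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:blocks}]
Denote the quantity in the theorem by $Q(J)$; it is a smooth function of $J$. The $P_\Lambda$ are orthogonal projections in $L^2(\pi_J)$, so
\begin{equation}\label{eqn:variational}
Q(J)=\max_{f,(k_\Lambda)}\pi_J\Big(2M_wf-zf^2-\sum_\Lambda r_\Lambda(f-k_\Lambda)^2\Big).
\end{equation}
Here $f$ is arbitrary and $k_\Lambda$ ranges over the functions that do not depend on the spins in $\Lambda$. This class of test functions does not involve $J$. The maximum is attained at $f=(z-B_J)^{-1}M_w$ and $k_\Lambda=P_\Lambda f$. We fix these functions and write $\mathcal L$ for the corresponding integrand in \eqref{eqn:variational}. With $r=\sum_\Lambda r_\Lambda$ we have
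\[
f=\sum_{N\geq0}(z+r)^{-N-1}\Big(\sum_\Lambda r_\Lambda P_\Lambda\Big)^NM_w .
\]
Each $P_\Lambda$ preserves odd functions and increasing functions. Hence $f$ and all $k_\Lambda$ are odd and increasing.

By \eqref{eqn:variational}, $Q(J')\geq\pi_{J'}(\mathcal L)$ for all $J'$, with equality at $J'=J$. Therefore $\partial Q/\partial J_{uv}\geq\Cov(g,\mathcal L)$. Apply \eqref{eqn:source} to the first term of $\mathcal L$, and \eqref{eqn:square} with $k=0$ and $k=k_\Lambda$ to the others. This gives
\begin{align*}
\frac18\,\frac{\partial Q}{\partial J_{uv}}&\geq\bE\Big[\Big(M_w-zf-\sum_\Lambda r_\Lambda(f-P_\Lambda f)\Big)\Delta f\Big]\\
&\qquad+\sum_\Lambda r_\Lambda\,\bE\big[(f-P_\Lambda f)\,\Delta k_\Lambda\big].
\end{align*}
The first expectation vanishes because $(z-B_J)f=M_w$. In the term indexed by $\Lambda$, condition on $(\zeta,\xi)$, which is independent of $\sigma$. Both $f$ and $\Delta k_\Lambda$ are then increasing in the spins of $\Lambda$, the latter by Lemma~\ref{lemma:delta_monotone}. By \eqref{eqn:fkg},
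\[
P_\Lambda\big((f-P_\Lambda f)\,\Delta k_\Lambda\big)\geq0 .
\]
Hence $\partial Q/\partial J_{uv}\geq0$.
\end{proof}

\subsection{Removing the field}

Let $h\geq0$. Add a ghost vertex $\fg$ with spin $\sigma_\fg=1$ and couplings $J_{x\fg}=h_x$, and put $\bar V=V\cup\{\fg\}$. In this subsection $\bP$ is the Edwards--Sokal coupling of $\sigma\sim\pi_{J,h}$ with a random set $\omega$ of pairs in $\bar V$, recalled in Appendix~\ref{appendix:ES}. We write $x\leftrightarrow y$ for connection in $\omega$, and set
\[
W=\{x\in V\mid x\not\leftrightarrow\fg\},\qquad M_W=\sum_{x\in W}\sigma_x .
\]
Given $\omega$, the cluster of $\fg$ has spin $1$ and the other clusters have independent uniform signs. Given only $W$, the spins in $W$ form a zero-field Ising model with the couplings $J$ restricted to $W$.

\begin{lemma}\label{lemma:ghost}
For $o\in V$ and $F\in\cF_+$,
\[
\Cov(\sigma_o,F)\le(n+1)\,\bE[M_WF].
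\]
\end{lemma}

\begin{proof}
For every set of pairs $\omega$ and every $x\in\bar V$, define
\[
\Psi(\omega)=\bE[F\mid\omega],\qquad \psi_x(\omega)=\one_{\{x\in W\}}\,\bE[\sigma_xF\mid\omega],\qquad\psi=\sum_{x\in V}\psi_x ,
\]
where the conditional expectation means averaging over the signs of the clusters not containing $\fg$. Since $F$ is increasing, $\psi_x\geq0$. Also $\bE\psi=\bE[M_WF]$. Joining a cluster to $\fg$ fixes its sign to $1$, so
\begin{equation}\label{eqn:add_edge}
\Psi(\omega\cup\{xy\})-\Psi(\omega)=\psi_x(\omega)\qquad\text{whenever }y\leftrightarrow\fg\text{ in }\omega .
\end{equation}
Splitting according to whether $o\in W$ gives
\[
\Cov(\sigma_o,F)=\bE\psi_o+I,\qquad I=\bE\big[\one_{\{o\leftrightarrow\fg\}}\Psi\big]-\bP(o\leftrightarrow\fg)\,\bE\Psi .
\]
It suffices to show that $I\le n\,\bE\psi$.

We use the notation of Lemma~\ref{lemma:even}: $\partial\eta$ is the set of odd-degree vertices of a set of pairs $\eta$, $\theta(\eta)$ is its weight, $Z$ is the normalizing constant, and $\bar H(\eta)=\bE H(\eta\cup\kappa)$ for a Bernoulli set $\kappa$. That lemma gives
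\begin{equation}\label{eqn:I}
Z^2I=\sum_{\substack{\partial\eta=\{o,\fg\}\\ \partial\eta'=\emptyset}}\theta(\eta)\theta(\eta')\bar\Psi(\eta)-\sum_{\substack{\partial\eta=\emptyset\\ \partial\eta'=\{o,\fg\}}}\theta(\eta)\theta(\eta')\bar\Psi(\eta).
\end{equation}
Every set of pairs whose odd-degree vertices are $o$ and $\fg$ contains a self-avoiding path from $o$ to $\fg$. Fix one such path for each such set.

Given $(\eta,\eta')$ in the first sum, let $o=x_0,\dots,x_m=\fg$ be the path chosen for $\eta\triangle\eta'$. Put $e_j=x_{j-1}x_j$ and
\[
\eta_j=\eta\triangle\{e_1,\dots,e_j\},\qquad\eta_j'=\eta'\triangle\{e_1,\dots,e_j\},\qquad0\le j\le m .
\]
Each step moves one pair from one set to the other. Hence $\eta_j\triangle\eta_j'=\eta\triangle\eta'$ and $\theta(\eta_j)\theta(\eta_j')=\theta(\eta)\theta(\eta')$, and
\[
\partial\eta_j=\{x_j\}\triangle\{\fg\},\qquad\partial\eta_j'=\{o\}\triangle\{x_j\}.
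\]
In particular $x_j$ is connected to $\fg$ in $\eta_j$. The map $(\eta,\eta')\mapsto(\eta_m,\eta'_m)$ is a bijection between the index sets of the two sums in \eqref{eqn:I}. Therefore
\[
Z^2I=\sum_{\substack{\partial\eta=\{o,\fg\}\\ \partial\eta'=\emptyset}}\ \sum_{j=1}^m\theta(\eta_j)\theta(\eta'_j)\big(\bar\Psi(\eta_{j-1})-\bar\Psi(\eta_j)\big).
\]
If $\eta_j=\eta_{j-1}\cup\{e_j\}$, the last bracket is non-positive, by \eqref{eqn:add_edge} with $y=x_{j-1}$. If $\eta_{j-1}=\eta_j\cup\{e_j\}$, it equals $\bar\psi_{x_{j-1}}(\eta_j)$, by \eqref{eqn:add_edge} with $y=x_j$. In both cases it is at most $\bar\psi(\eta_j)$.

Finally, the map $(\eta,\eta',j)\mapsto(\eta_j,\eta_j')$ is injective. Indeed, $\eta_j\triangle\eta_j'$ determines the path, and $\partial\eta_j'$ determines $x_j$ and hence $j$. Summing over the possible values $y$ of $x_j$ and using Lemma~\ref{lemma:even} again, we obtain
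\[
I\le\sum_{y\in\bar V\setminus\{o\}}\bP(o\leftrightarrow y)\,\bE\big[\one_{\{y\leftrightarrow\fg\}}\psi\big]\le n\,\bE\psi .\qedhere
\]
\end{proof}

Theorem~\ref{theorem:resolvent} turns this into a functional inequality that is uniform in the field.

\begin{proposition}\label{proposition:field}
Suppose that $h\geq0$ or $h\le0$. For $o\in V$ and $F\in\cF_+$,
\[
0\le\Cov_{J,h}(\sigma_o,F)\le(n+1)\sqrt{\cR(J)\,\cE_{J,h}(F)} .
\]
\end{proposition}

\begin{proof}
The lower bound is \eqref{eqn:fkg}. For the upper bound we may assume $h\geq0$, since otherwise we can replace $h$ by $-h$ and $F(\sigma)$ by $-F(-\sigma)$.

Condition on $W$. Let $\cE_W$ be the Dirichlet form of the zero-field model on $W$, and let $\cR_W$ be the integrated autocorrelation of its magnetization; both are zero if $W$ is empty. Let $F_W$ be $F$ with the spins outside $W$ set to $1$. The Cauchy--Schwarz inequality for $\cE_W$ gives
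\[
\bE[M_WF\mid W]\le\sqrt{\cR_W\,\cE_W(F_W)} .
\]
Let $J^W\le J$ be obtained by setting all couplings not contained in $W$ to zero. Then
\[
\cR_W=R_{J^W}(\one_W,0)\le R_J(\one_W,0)\le\cR(J).
\]
The first inequality is Theorem~\ref{theorem:resolvent}. The second holds because $\pi_J(\sigma_xS_J(t)\sigma_y)\geq0$ for all $x,y$, by \eqref{eqn:fkg}. Moreover, conditioning on more information reduces the expected conditional variance, so
\[
\bE\,\cE_W(F_W)=\sum_{x\in V}\bE\Var\big(F\mid\sigma_{V\setminus\{x\}},W\big)\le\sum_{x\in V}\bE\Var\big(F\mid\sigma_{V\setminus\{x\}}\big)=\cE_{J,h}(F).
\]
Jensen's inequality now gives $\bE[M_WF]\le\sqrt{\cR(J)\cE_{J,h}(F)}$, and Lemma~\ref{lemma:ghost} completes the proof.
\end{proof}

\subsection{Slowly varying fields}

\begin{lemma}\label{lemma:annealing}
Let $h(s)$, $0\le s\le T$, be a continuous, piecewise linear path of fields with $|\dot h_x(s)|\le\rho$. Assume that
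\begin{enumerate}[(a)]
\item the coordinates are all increasing in $s$ or all decreasing in $s$,
\item for each $s$, either $h(s)\geq0$ or $h(s)\le0$.
\end{enumerate}
Let $F\in\cF_+$ take values in $[0,1]$ and let $F_s$ solve \eqref{eqn:backward}. Then
\[
\big|\pi_{J,h(T)}(F)-\pi_{J,h(0)}(F_0)\big|\le n(n+1)\,\rho\,\sqrt{\tfrac32\,\cR(J)\,T}.
\]
\end{lemma}

\begin{proof}
Write $\pi_s$, $\Cov_s$ and $\cE_s$ for the objects with field $h(s)$, and let $\varepsilon\le1$ be the left side of the claimed inequality. By Lemma~\ref{lemma:propagation}, $F_s$ is increasing with values in $[0,1]$. Since $\pi_s$ is reversible for $A_{J,h(s)}$, for all but finitely many $s$ we have
\begin{align}
\frac{\dd}{\dd s}\pi_s(F_s)&=\sum_x\dot h_x(s)\Cov_s(\sigma_x,F_s),\label{eqn:first_moment}\\
\frac{\dd}{\dd s}\pi_s(F_s^2)&=2\,\cE_s(F_s)+\sum_x\dot h_x(s)\Cov_s(\sigma_x,F_s^2).\label{eqn:second_moment}
\end{align}
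By (a) and \eqref{eqn:fkg}, the terms in \eqref{eqn:first_moment} have the same sign for all $x$ and $s$. Hence
\begin{equation}\label{eqn:epsilon}
\varepsilon=\int_0^T\sum_x|\dot h_x(s)|\Cov_s(\sigma_x,F_s)\,\dd s .
\end{equation}
The functions $F_s^2$ and $2F_s-F_s^2$ are increasing, so
\[
0\le\Cov_s(\sigma_x,F_s^2)\le2\Cov_s(\sigma_x,F_s).
\]
Integrating \eqref{eqn:second_moment} therefore gives $2\int_0^T\cE_s(F_s)\,\dd s\le1+2\varepsilon\le3$. By (b), we may insert Proposition~\ref{proposition:field} in \eqref{eqn:epsilon}. With the Cauchy--Schwarz inequality this yields
\[
\varepsilon\le n(n+1)\rho\sqrt{\cR(J)}\int_0^T\sqrt{\cE_s(F_s)}\,\dd s\le n(n+1)\rho\sqrt{\tfrac32\,\cR(J)\,T}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:mixing}]
Write $S=S_{J,h}$ and $\pi=\pi_{J,h}$, and put $L=\frac12\log(32n)$. The time $T$ in the theorem is chosen so that
\begin{equation}\label{eqn:choice}
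n(n+1)\,\frac LT\,\sqrt{\tfrac32\,\cR(J)\,T}=\frac18 .
\end{equation}
We first note that
\begin{equation}\label{eqn:strong_field}
h'\geq0\ \text{ and }\ h'_x\geq L\quad\Longrightarrow\quad\pi_{J,h'}(\sigma_x=-1)\le\e^{-2L}=\frac1{32n}.
\end{equation}
Indeed, by \eqref{eqn:fkg} this probability is largest when the field is $L$ at $x$ and zero elsewhere. In that case it equals $(1+\e^{2L})^{-1}$, by the symmetry of $\pi_J$.

Let $F\in\cF_+$ take values in $[0,1]$.

\smallskip
\textit{Upper bound.} Take $h_x(s)=\max\{h_x,L(1-s/T)\}$. This path lies above $h$, ends at $h$, and satisfies the hypotheses of Lemma~\ref{lemma:annealing} with $\rho=L/T$. By \eqref{eqn:strong_field}, $\pi_{J,h(0)}(+)\geq31/32$. Lemmas~\ref{lemma:propagation} and~\ref{lemma:annealing} and \eqref{eqn:choice} give
\[
S(T)F(+)\le F_0(+)\le\pi_{J,h(0)}(F_0)+\tfrac1{32}\le\pi(F)+\tfrac18+\tfrac1{32}.
\]

\textit{Lower bound.} Take $h_x(s)=\min\{h_x,L(2s/T-1)\}$. This path lies below $h$. It is non-positive up to time $T/2$ and non-negative afterwards, so Lemma~\ref{lemma:annealing} applies with $\rho=2L/T$. Since $h(0)\equiv-L$, symmetry and \eqref{eqn:strong_field} give $\pi_{J,h(0)}(-)\geq31/32$. Thus
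\[
S(T)F(-)\geq F_0(-)\geq\pi_{J,h(0)}(F_0)-\tfrac1{32}\geq\pi_{J,h(T)}(F)-\tfrac14-\tfrac1{32}.
\]
The fields $h(T)$ and $h$ differ only on $U=\{x\mid h_x>L\}$. By \eqref{eqn:strong_field}, both Gibbs measures give probability at least $31/32$ to the event that $\sigma=1$ on $U$, and they agree conditionally on this event. Hence $\pi_{J,h(T)}(F)\geq\pi(F)-1/32$.

\smallskip
\textit{Conclusion.} The two bounds give $S(T)F(+)-S(T)F(-)\le15/32$. Write $\osc F=\max F-\min F$. Since $S(T)$ preserves $\cF_+$, rescaling and iteration show that
\[
\osc S(kT)F\le2^{-k}\osc F\qquad\text{for all }F\in\cF_+\text{ and all integers }k\geq0 .
\]
Couple the processes started from all configurations by using the same update times and the same uniform random variables. As $p_x$ is increasing, this coupling preserves the order. The probability that the processes have not all met by time $kT$ is at most the expected number of disagreements between those started from $+$ and from $-$. That number is
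\[
\tfrac12\big(S(kT)M(+)-S(kT)M(-)\big)\le n2^{-k}.
\]
Taking $k=\lceil\log_2(4n)\rceil$ gives the bound on $\tmix$. Applying the same coupling to an eigenfunction gives $\e^{-kT/\trel}\le n2^{-k}$ for every $k$, and so $\trel\le T/\log2$.
\end{proof}

\appendix

\section{Cluster representations}\label{appendix}

The facts in this appendix are known, and we include their short proofs. For a pair $e=xy$ we write $\sigma_e=\sigma_x\sigma_y$.

\subsection{Two replicas}

\begin{lemma}[cf.~\cite{CMR98,MNS08}]\label{lemma:replica}
Let $(\sigma,\zeta,\omega)$ be as in \eqref{eqn:omega} and let $x\in V$. The law of this triple is invariant under reversing both $\sigma$ and $\zeta$ on $C_x$, and under $\sigma\mapsto-\sigma$, with $\omega$ kept fixed in both cases.
\end{lemma}

\begin{proof}
The probability of $(\sigma,\zeta,\omega)$ is proportional to a product over pairs. A pair $e\in\omega$ contributes $\e^{2J_e}(1-\e^{-4J_e})\one_{\{\sigma_e=\zeta_e=1\}}$. A pair $e\notin\omega$ contributes $\e^{2J_e}\e^{-4J_e}$ if $\sigma_e=\zeta_e=1$, contributes $\e^{-2J_e}$ if $\sigma_e=\zeta_e=-1$, and contributes $1$ otherwise. The product is thus
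\[
\prod_{e\in\omega}\big(\e^{2J_e}-\e^{-2J_e}\big)\one_{\{\sigma_e=\zeta_e=1\}}\ \prod_{e\notin\omega}\e^{-J_e(1+\sigma_e\zeta_e)} .
\]
Both maps are involutions. They preserve $\sigma_e\zeta_e$ for every $e$, and they preserve $\sigma_e$ and $\zeta_e$ for $e\in\omega$. Hence they preserve the product.
\end{proof}

\subsection{The ghost vertex and even subgraphs}\label{appendix:ES}

Let $h\geq0$, $\bar V=V\cup\{\fg\}$, $J_{x\fg}=h_x$ and $\sigma_\fg=1$. The coupling of \cite{ES88} is the measure
\[
\bP(\sigma,\omega)\propto\prod_{e\in\omega}(\e^{2J_e}-1)\one_{\{\sigma_e=1\}},
\]
where $\omega$ is a set of pairs in $\bar V$. Since $1+(\e^{2J_e}-1)\one_{\{\sigma_e=1\}}=\e^{J_e(1+\sigma_e)}$, the law of $\sigma$ is $\pi_{J,h}$. Given $\omega$, the clusters not containing $\fg$ carry independent uniform signs. So the law of $\omega$ is proportional to $2^{c(\omega)}\prod_{e\in\omega}(\e^{2J_e}-1)$, where $c(\omega)$ is the number of clusters.

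Prescribing the set $W$ of vertices not connected to $\fg$ excludes all pairs between $W$ and its complement, and puts no constraint on the pairs inside $W$. Summing over the latter shows that, given $W$, the spins in $W$ form a zero-field Ising model.

Put $\theta_e=\tanh J_e$ and $\theta(\eta)=\prod_{e\in\eta}\theta_e$. Let $\partial\eta$ be the set of vertices of $\bar V$ with odd degree in $\eta$, and let $Z=\sum_{\partial\eta=\emptyset}\theta(\eta)$. Let $\kappa$ contain each pair $e$ independently with probability $\theta_e$. For a function $H$ on sets of pairs, put $\bar H(\eta)=\bE H(\eta\cup\kappa)$.

\begin{lemma}[cf.~\cite{GJ09,GJ18}]\label{lemma:even}
For all $x,y\in\bar V$, possibly equal, and all $H$,
\[
\frac1Z\sum_{\partial\eta=\{x\}\triangle\{y\}}\theta(\eta)\bar H(\eta)=\bE\big[\one_{\{x\leftrightarrow y\}}H(\omega)\big].
\]
\end{lemma}

\begin{proof}
For $\eta\subseteq\omega$ we have
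\[
\theta(\eta)\,\bP(\eta\cup\kappa=\omega)=\prod_{e\in\omega}\theta_e\prod_{e\notin\omega}(1-\theta_e).
\]
Subsets $\eta\subseteq\omega$ with $\partial\eta=\{x\}\triangle\{y\}$ exist exactly when $x\leftrightarrow y$. They then form a coset of the cycle space of $\omega$, which has $2^{|\omega|-|\bar V|+c(\omega)}$ elements. Since $2\theta_e/(1-\theta_e)=\e^{2J_e}-1$, the two sides of the identity agree up to a constant factor that does not depend on $x$, $y$ or $H$. Taking $x=y$ and $H=1$ shows that this factor is one.
\end{proof}

\end{document}
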